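# The two families conjecture is false

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 2005 Cohn, Kleinberg, Szegedy and Umans stated two conjectures, each of which implies that the exponent of matrix multiplication is 2. The first was refuted in 2016 by the cap set method. We refute the second, the two families conjecture, by proving a power saving for the simultaneous double product property that is uniform over all finite abelian groups. The proof uses only counting and Shannon entropy.

## 1. Introduction

Let $A_i,B_i$ ($i\in[n]$) be nonempty subsets of a finite abelian group $G$. Put $D_i=A_i+B_i$ and $D=\bigcup_iD_i$. The pairs have the *simultaneous double product property* (SDPP) if

$$|D_i|=|A_i||B_i|\ \text{ for all } i,\qquad (A_j+B_k)\cap D=\varnothing\ \text{ for all } j\ne k .$$

This is [CKSU, Definition 4.1], with $B_i$ replaced by $-B_i$. By [CKSU, Theorem 4.4], every such family gives a bound on the exponent $\omega$ of matrix multiplication:

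$$\sum_i(|A_i||B_i|)^{\omega/2}\le |G|^{3/2}. \tag{1}$$

So the following conjecture would imply $\omega=2$.

**Two families conjecture** [CKSU, Conjecture 4.7]. *For arbitrarily large $n$, some abelian group of order $n^{2+o(1)}$ contains $n$ pairs with the SDPP and with $|A_i||B_i|\ge n^{2-o(1)}$.*

### Previous results

The $A_i$ are pairwise disjoint, as are the $B_i$, and $|A_i||B_i|\le|G|$. This gives the trivial bound $\sum_i|A_i||B_i|\le|G|^{3/2}$. The conjecture would make its exponent sharp.

Blasiak, Church, Cohn, Grochow, Naslund, Sawin and Umans [BCC+] refuted the other conjecture of [CKSU], on strong uniquely solvable puzzles. Their theorem also rules out the two families conjecture in groups of bounded exponent. They note that this covers "only very special cases" of it. Their method bounds tricolored sum-free sets, so Behrend's construction prevents it from working in general cyclic groups.

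For arbitrary groups, Pratt [P] improved the packing bounds by a factor $o(1)$, using the arithmetic removal lemma. He also showed that the conjecture would fail if skew corner-free subsets of $[N]^2$ had size $O(N^{4/3-\varepsilon})$. That route closed when Beker [Be], improving on Pohoata and Zakharov [PZ], constructed such sets of size $N^{2-o(1)}$.

The recent bound $\omega\le9/4$ [O], and the barrier for its ingredients in [ABZ], do not decide the conjecture. To my knowledge, no power saving over the trivial bound was known even for groups of prime order.

### New results

We prove a power saving in all abelian groups. It needs only the one-sided form of the SDPP.

**Theorem 1.** *There is an absolute constant $c>0$ with the following property. Let $A_i,B_i$ be nonempty subsets of a finite abelian group $G$, and let $D=\bigcup_i(A_i+B_i)$. Suppose that $|A_i+B_i|=|A_i||B_i|$ for all $i$, and that $(A_j+B_k)\cap D=\varnothing$ whenever $j<k$. Then*

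$$\sum_i(|A_i||B_i|)^{1+c}\le|G|\,|D|^{1/2}.$$

Since $|D|\le|G|$, we immediately get:

**Corollary 2.** *The two families conjecture is false: $n$ pairs with the SDPP and $|A_i||B_i|\ge n^{2-o(1)}$ require $|G|\ge n^{2+4c/3-o(1)}$. Moreover, no choice of abelian groups and subsets in (1) gives a bound better than $\omega\le2+2c$.*

I have not computed the constant $c$, and the proof gives a very small one. The theorem gives no lower bound on $\omega$ itself. It also leaves open whether general simultaneous *triple* product constructions in abelian groups of unbounded exponent can prove $\omega=2$.

### Outline

In a nearly extremal family, many of the sets $D_i$ overlap heavily, so $D$ has many approximate factorizations $A_i+B_i$. The SDPP forces these factorizations to commute approximately (§3–4). Any bounded number of them then behave like ways of splitting the coordinates of one product set into two groups.

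This lets us take two random points and form hybrids, which take some coordinates from one point and the rest from the other (§6). The main step shows that the coordinatewise majority of three hybrids is almost determined by those three points, even when the factorizations are hidden (§5, §7). Together with an entropy form of the SDPP, this forces a bounded entropy to grow geometrically (§8).

We use conditionally independent copies in the manner of [KT] and [GGMT], and Broder's minimum-hash device [Br]. The only results used without proof are standard inequalities.

## 2. Reduction to balanced families

Call an SDPP family *balanced of size $m$* if $|A_i|=|B_i|=m$ for all $i$. For such a family, both $|D|/m^2$ and $|G|/(nm)$ are at least 1.

**Theorem 3.** *There is $c_0>0$ such that every balanced family of size $m$ satisfies*

$$\max\left(\frac{|D|}{m^2},\ \frac{|G|}{nm}\right)\ge m^{c_0}.$$

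*Proof of Theorem 1 from Theorem 3.* For a word $u\in[n]^N$, put $A_u=\prod_lA_{u_l}$ and $B_u=\prod_lB_{u_l}$. Let $W$ be the set of all rearrangements of one word, and let $L$ be the common value of $|A_u||B_u|$ on $W$.

Distinct $u,v\in W$ have $u_l<v_l$ for some $l$, so $A_u+B_v$ misses $D^N$. Hence the pairs $(A_u\times B_v,\ B_u\times A_v)$, for $(u,v)\in W^2$, form a balanced family of size $L$ in $G^{2N}$. Its sumsets lie in $D^{2N}$.

The numbers $|D|^{N}/L$ and $|G|^{2N}/(|W|^2L)$ are both at least 1. By Theorem 3, their product is at least $L^{c_0/2}$. With $c=c_0/4$, this says

$$|W|L^{1+c}\le(|G||D|^{1/2})^N.$$

Sum over the at most $(N+1)^n$ classes $W$, take $N$th roots, and let $N\to\infty$. ∎

**Standing assumption.** Suppose that Theorem 3 fails. Cartesian powers of balanced families are balanced. So there is a sequence of balanced families with $m\to\infty$ and

$$|D|\le m^{2+o(1)},\qquad |G|\le nm^{1+o(1)}. \tag{2}$$

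We fix this sequence and derive a contradiction. Terms $o(1)$ may depend on parameters that stay fixed along the sequence.

**All logarithms and entropies are to base $m^2$.** Thus a uniform point of $D_i$ has entropy 1, and the logarithm of a constant is $o(1)$.

We write $H$ for entropy and $I$ for mutual information. The *total correlation* of $X_1,\dots,X_k$ is $\sum_jH(X_j)-H(X_1,\dots,X_k)$. It does not increase when each $X_j$ is replaced by a function of $X_j$.

## 3. Two maps

Each $x\in D_i$ is uniquely $a_i(x)+b_i(x)$ with $a_i(x)\in A_i$ and $b_i(x)\in B_i$. On $D_i\cap D_k$, define

$$\sigma_{ik}=a_i-b_k=a_k-b_i,\qquad \tau_{ik}=a_i-a_k=b_k-b_i .$$

**Lemma 4.**

1. *Each fibre of $\sigma_{ik}$ or $\tau_{ik}$ is a rectangle $A'+B'$, with $A'\subseteq A_i$ and $B'\subseteq B_i$.*
2. *The map $(\sigma_{ik},\tau_{ik})$ is injective.*
3. *For fixed $k$, the images of the maps $\sigma_{ik}$, $i\in[n]$, are pairwise disjoint. The same holds for $\tau$.*

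*Proof.* (1) The fibre of $\sigma_{ik}$ over $z$ consists of the points $a+b$ with $a\in A_i\cap(B_k+z)$ and $b\in B_i\cap(A_k-z)$. For $\tau_{ik}$, interchange $A_k$ and $B_k$.

(2) We have $\sigma_{ik}+\tau_{ik}=a_i-b_i$. If $a-b=a'-b'$ with $a,a'\in A_i$ and $b,b'\in B_i$, then $a+b'=a'+b$. Hence $a=a'$ and $b=b'$.

(3) If $\sigma_{ik}(x)=\sigma_{jk}(x')$, then $a_i(x)+b_j(x')=a_k(x')+b_k(x)\in D$. If $\tau_{ik}(x)=\tau_{jk}(x')$, then $a_i(x)+b_j(x')=a_k(x)+b_k(x')\in D$. In both cases the SDPP gives $i=j$. ∎

For $K\ge2$, call $(i,k)$ *$K$-good* if $\sigma_{ik}$ and $\tau_{ik}$ each take at most $Km$ values. By Lemma 4(3) and (2),

$$\text{the proportion of pairs that are not $K$-good is at most } m^{o(1)}/K. \tag{3}$$

The next lemma is the entropy form of the SDPP.

**Lemma 5.** *Let $i,u,v$ be random variables with $u,v\in D_i$ and $H(i\mid u,v)\ge\log n-o(1)$. Put $\xi=a_i(v)-a_i(u)$. Then*

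$$H(u,v)\le\tfrac32+H(\xi\mid u,v)+o(1).$$

*Proof.* Let $k$ be a conditionally independent copy of $i$ given $(u,v,\xi)$. Then $u,v\in D_k$ and $a_k(v)-a_k(u)=\xi$. Hence $\tau_{ik}(u)=\tau_{ik}(v)$.

The triple $(k,u,\sigma_{ik}(v))$ determines $i$, by Lemma 4(3). It therefore determines $\tau_{ik}(v)$, and then $v$, by Lemma 4(2). This triple takes at most $nm^2|G|$ values, so

$$H(i,k,u,v)\le2\log n+\tfrac32+o(1).$$

On the other hand, $\xi$ is a function of $(i,u,v)$, so

$$\begin{aligned}H(i,k,u,v)&=H(u,v)+H(\xi\mid u,v)+2H(i\mid u,v,\xi)\\&=H(u,v)-H(\xi\mid u,v)+2H(i\mid u,v).\end{aligned}$$

Comparing the two gives the claim. ∎

## 4. Common coordinates

Call two functions on a set *equivalent* if each determines the other.

**Lemma 6.** *Let $(i,k)$ be $K$-good, and let $\Omega\subseteq D_i\cap D_k$ have $|\Omega|\ge m^2/K$. Write $a,b,a',b'$ for $a_i,b_i,a_k,b_k$. Then there are a set $\Omega'\subseteq\Omega$ with $|\Omega'|\ge m^2/K^{O(1)}$, and functions $P,Q,R,S$ on $\Omega'$, such that:*

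- *$P$ is a function of $a$ and also a function of $a'$. The same holds for $Q$ with $a$ and $b'$, for $R$ with $b$ and $a'$, and for $S$ with $b$ and $b'$.*
- *$(P,Q)$ is equivalent to $a$, and $(R,S)$ is equivalent to $b$.*

*Proof.* In this proof, $\lesssim$ and $\approx$ hide factors $K^{O(1)}$, and *dense* means of size $\gtrsim m^2$. Put $E=D_i\cap D_k$, $\sigma=\sigma_{ik}$ and $\tau=\tau_{ik}$.

*Step 1: fibre sizes.* For $x\in E$, let $N_{aa'}(x)$ count the points of $E$ with the same values of $a$ and $a'$ as $x$. Define $N_{ab'},N_{ba'},N_{bb'}$ in the same way.

By Lemma 4(1), the $\sigma$-fibre through $x$ is a rectangle with sides $N_{ab'}$ and $N_{ba'}$. The $\tau$-fibre has sides $N_{aa'}$ and $N_{bb'}$. There are at most $Km$ fibres of each kind. So each of the inequalities

$$N_{ab'}N_{ba'}\ge\frac m{20K^2},\qquad N_{aa'}N_{bb'}\ge\frac m{20K^2} \tag{4}$$

fails at no more than $m^2/(20K)$ points.

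The sum $\sum_xN_{aa'}(x)N_{ab'}(x)$ counts triples $(x,x_1,x_2)$ with a common value of $a$, with $a'(x_1)=a'(x)$, and with $b'(x_2)=b'(x)$. Here $x_1$ and $x_2$ determine $x$, so the sum is at most $m^3$. By Markov's inequality and symmetry, each of the four products

$$N_{aa'}N_{ab'},\quad N_{ba'}N_{bb'},\quad N_{aa'}N_{ba'},\quad N_{ab'}N_{bb'}$$

is at most $20Km$ outside a set of at most $m^2/(20K)$ points.

Call a point *regular* if all six inequalities hold there. At least half of $\Omega$ is regular. At a regular point,

$$N_{aa'}^2=\frac{(N_{aa'}N_{ab'})(N_{aa'}N_{ba'})}{N_{ab'}N_{ba'}}\lesssim m,$$

and the same bound holds for the other three counts. With (4), all four counts are $\approx\sqrt m$.

*Step 2: one common function.* Let $\Omega_1$ be any dense set of regular points. For $x\in\Omega_1$, put

$$Z(x)=\{\sigma(y):y\in\Omega_1,\ a(y)=a(x)\},\qquad Z'(x)=\{\sigma(y):y\in\Omega_1,\ a'(y)=a'(x)\}.$$

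Each element of $Z(x)$ accounts for $\approx\sqrt m$ of the at most $m$ points of $E$ with $a=a(x)$. Thus $|Z(x)|\lesssim\sqrt m$, and likewise $|Z'(x)|\lesssim\sqrt m$.

The pair $(a,a')$ takes $\lesssim m^{3/2}$ values on regular points. So at least half of the points $x\in\Omega_1$ share their value of $(a,a')$ with $\gtrsim\sqrt m$ points of $\Omega_1$. Since $\sigma=a'-b$ is injective on a fibre of $(a,a')$, these $x$ satisfy $|Z(x)\cap Z'(x)|\gtrsim\sqrt m$.

Order $G$ uniformly at random. For each such $x$,

$$\Pr[\min Z(x)=\min Z'(x)]=\frac{|Z(x)\cap Z'(x)|}{|Z(x)\cup Z'(x)|}\gtrsim1.$$

Hence, for some order, the two minima agree on a dense subset. On that subset, call their common value $P(x)$. It is a function of $a$ and also a function of $a'$.

If $P(x)=z$, then the values $a(x)$ and $a'(x)$ both occur on the rectangle $\sigma^{-1}(z)$, and this rectangle contains a regular point. So on a level set of $P$, each of $a$ and $a'$ takes $\lesssim\sqrt m$ values.

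*Step 3: all four functions.* Interchanging $a$ with $b$, or $a'$ with $b'$, interchanges $\sigma$ and $\tau$ up to sign and preserves regularity. Apply Step 2 four times in succession, starting from the regular points of $\Omega$. This gives $P,Q,R,S$ on a dense set $\Omega_2\subseteq\Omega$.

On a level set of $(P,Q)$, each of $a'$ and $b'$ takes $\lesssim\sqrt m$ values, so the level set has $\lesssim m$ points. It is also a union of $a$-fibres of $\Omega_2$. Delete the $a$-fibres with fewer than $|\Omega_2|/(2m)$ points. This removes at most half of $\Omega_2$, and each level set now consists of $\lesssim1$ fibres. Keep only the largest fibre in each level set.

The remaining set is dense, and on it $(P,Q)$ determines $a$. Repeat this with $(R,S)$ and $b$. ∎

**Lemma 7.** *Let $i_1,\dots,i_T$ be pairwise $K$-good, and let $\Omega\subseteq\bigcap_tD_{i_t}$ have $|\Omega|\ge m^2/K$. Then there are a set $\Omega'\subseteq\Omega$ with $|\Omega'|\ge m^2/K^{O_T(1)}$, and functions $\pi_\alpha$ on $\Omega'$ indexed by $\alpha\in\{0,1\}^T$, such that for every $t$,*

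$$a_{i_t}\text{ is equivalent to }(\pi_\alpha)_{\alpha_t=0},\qquad b_{i_t}\text{ is equivalent to }(\pi_\alpha)_{\alpha_t=1}.$$

*For $x$ uniform in $\Omega'$, the variables $\pi_\alpha(x)$ have total correlation $O_T(\log K)$.*

*Proof.* For $T=1$, take $\pi_0=a_{i_1}$ and $\pi_1=b_{i_1}$.

Suppose that the functions have been constructed for $T$ indices, and let $k=i_{T+1}$. Apply Lemma 6 successively to the pairs $(i_t,k)$ for $t\le T$, each time replacing $K$ by a suitable power. Call the resulting set $\Omega_1$.

By two applications of Cauchy–Schwarz, at least $|\Omega_1|^4/m^4$ pairs $(x,x_*)\in\Omega_1^2$ have both of

$$x^0=a_k(x)+b_k(x_*),\qquad x^1=a_k(x_*)+b_k(x)$$

in $\Omega_1$. Fix an $x_*$ for which the set $\Omega'$ of such $x$ has size at least $|\Omega_1|^3/m^4$. Define

$$\pi_{\alpha0}(x)=\pi_\alpha(x^0),\qquad\pi_{\alpha1}(x)=\pi_\alpha(x^1).$$

The tuple $(\pi_{\alpha0})_\alpha$ is equivalent to $x^0$, and hence to $a_k(x)$. Likewise, $(\pi_{\alpha1})_\alpha$ is equivalent to $b_k(x)$.

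Now let $t\le T$, and let $P,Q,R,S$ be the functions for the pair $(i_t,k)$. The tuple $(\pi_{\alpha0},\pi_{\alpha1})_{\alpha_t=0}$ is equivalent to $(a_{i_t}(x^0),a_{i_t}(x^1))$. This is equivalent to $(P(x),Q(x_*),P(x_*),Q(x))$, and so to $a_{i_t}(x)$. The same argument with $R,S$ handles $b_{i_t}$. This completes the induction.

For the last assertion, split any collection of the $\pi_\alpha$ in two according to the value of $\alpha_t$. The mutual information between the two parts is at most

$$I(a_{i_t}(x);b_{i_t}(x))\le\log(m^2/|\Omega'|).$$

A total of $2^T-1$ such splits separates all the variables. ∎

## 5. A rigidity lemma

We next show that if $a_i(p)-a_i(p^*)$ reveals almost nothing about $i$, then $p$ almost determines $p^*$.

**Lemma 8.** *For every $\theta>0$ there is $\eta>0$ such that the following holds for all sufficiently large $m$. Let $i,p,p^*$ be random variables with $p,p^*\in D_i$, and put $\Delta=a_i(p)-a_i(p^*)$. If*

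$$H(p^*)\ge1-\eta\quad\text{and}\quad H(i\mid p,p^*,\Delta)\ge\log n-\eta,$$

*then $H(p^*\mid p)\le\theta$.*

*Proof.* Fix an integer $s\ge\max(2,4/\theta)$. For $\mathbf i\in[n]^s$, define on $\bigcap_tD_{i_t}$ the map

$$\Phi_{\mathbf i}=(\tau_{i_ti_u})_{t<u}.$$

For $x\in\bigcap_tD_{i_t}$, call $(\mathbf i,x)$ *heavy* if the fibre of $\Phi_{\mathbf i}$ through $x$ has more than $m^{4/s}$ points.

*Claim. There is $\gamma=\gamma(s)>0$ such that at most $n^sm^{2-2\gamma+o(1)}$ pairs are heavy.*

Put $K=m^{2\gamma}$, so that $\log K=\gamma$. By (3), it suffices to show that a pairwise $K$-good tuple has fewer than $m^2/K$ heavy points.

Suppose it has at least that many. Apply Lemma 7 to the set of heavy points, and let $x$ be uniform in $\Omega'$. Write $\Phi=\Phi_{\mathbf i}(x)$ and $\mu_\alpha=H(\pi_\alpha(x))$. Both $H(x)$ and $\sum_\alpha\mu_\alpha$ equal $1+O_s(\gamma)$. There are at most $m^{2-4/s}$ heavy fibres, so

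$$H(\Phi)\le1-2/s. \tag{5}$$

Fix $t\ne u$. Abbreviate $a=a_{i_t}$, $b=b_{i_t}$, $\sigma=\sigma_{i_ti_u}$ and $\tau=\tau_{i_ti_u}$. The fibres $R_z=\tau^{-1}(z)$ are disjoint rectangles in $D_{i_t}$. By Jensen's inequality,

$$I(a;b\mid\tau)\le\mathbb E\log\frac{|R_\tau|}{|R_\tau\cap\Omega'|}\le\log\frac{m^2}{|\Omega'|}=O_s(\gamma).$$

The same bound holds with $\sigma$ in place of $\tau$.

If $\alpha_t\neq\alpha_u$, then $\pi_\alpha$ is a function of $(a,\tau)$ and also a function of $(b,\tau)$. So $H(\pi_\alpha\mid\tau)\le I(a;b\mid\tau)=O_s(\gamma)$. Every nonconstant $\alpha$ has such a pair $t,u$. Therefore

$$H(x\mid\Phi)\le\mu_{0\cdots0}+\mu_{1\cdots1}+O_s(\gamma). \tag{6}$$

If $\alpha_t=\alpha_u$, the same argument gives $H(\pi_\alpha\mid\sigma)=O_s(\gamma)$. Goodness gives $H(\sigma)\le\frac12+\gamma$. By the bound on total correlation, it follows that

$$\sum_{\alpha_t=\alpha_u}\mu_\alpha\le\tfrac12+O_s(\gamma).$$

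Hence $\sum_\alpha\mu_\alpha(-1)^{\alpha_t+\alpha_u}\le O_s(\gamma)$ for all $t\neq u$, and so

$$s^2(\mu_{0\cdots0}+\mu_{1\cdots1})\le\sum_\alpha\mu_\alpha\Big(\sum_t(-1)^{\alpha_t}\Big)^2\le s+O_s(\gamma).$$

With (6), this gives $H(\Phi)\ge1-1/s-O_s(\gamma)$. For small $\gamma$ this contradicts (5), which proves the claim.

Now let $\mathbf i$ consist of $s$ conditionally independent copies of $i$ given $(p,p^*,\Delta)$. Then

$$\Phi_{\mathbf i}(p)=\Phi_{\mathbf i}(p^*),\qquad H(\mathbf i\mid p,p^*)\ge s\log n-s\eta .$$

Let $\rho$ be the probability that $(\mathbf i,p^*)$ is heavy. This pair has at most $n^sm^2$ possible values. Conditioning on whether it is heavy, and using the claim, gives

$$s\log n+1-(s+1)\eta\le H(\mathbf i,p^*)\le s\log n+1-\rho\gamma+o(1).$$

Thus $\rho\le(s+1)\eta/\gamma+o(1)$. Finally,

$$H(p^*\mid p)\le H(p^*\mid p,\mathbf i)+s\eta\le H\big(p^*\mid\mathbf i,\Phi_{\mathbf i}(p^*)\big)+s\eta\le\frac2s+\rho+s\eta .$$

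This is at most $\theta$ when $\eta$ is small and $m$ is large. ∎

We now fix the remaining constants. Put $\theta=1/40$, take $\eta$ from Lemma 8, and put

$$M=\lceil8/\eta\rceil,\qquad T=36M+2^{36M}.$$

None of these depends on $m$.

## 6. Random cubes

Let $\Lambda=\{0,1\}^T$, and call its subsets *regions*. The two *half-cubes in coordinate $t$* are $e_t=\{\alpha:\alpha_t=0\}$ and its complement. For $J\subseteq[T]$, a *$J$-cell* is a region obtained by fixing the coordinates in $J$. A *$J$-region* is a union of $J$-cells.

A *cube* consists of indices $i_1,\dots,i_T$ and points $y_f\in\bigcap_tD_{i_t}$, one for each region $f$, such that for all $t$,

$$a_{i_t}(y_f)\text{ depends only on }f\cap e_t,\qquad b_{i_t}(y_f)\text{ depends only on }f\setminus e_t .$$

One should think of $y_f$ as the hybrid that agrees with $y_\Lambda$ on $f$ and with $y_\varnothing$ elsewhere. Write $\delta_f=y_f-y_\varnothing$ and $i_J=(i_t)_{t\in J}$. Cubes have two exact properties.

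**Additivity.** *If $f$ and $h$ are disjoint, then $\delta_{f\cup h}=\delta_f+\delta_h$. Also $\delta_{f\cap e_t}=a_{i_t}(y_f)-a_{i_t}(y_\varnothing)$.*

The second identity follows directly from the definition. For the first, take distinct $\alpha,\beta\in\Lambda$ and a coordinate $t$ with $\alpha_t\neq\beta_t$. Adding $\alpha$ to $f$ changes only one of the two summands $a_{i_t}(y_f)$ and $b_{i_t}(y_f)$. That summand does not depend on whether $\beta\in f$. So the change in $y_f$ caused by adding $\alpha$ is independent of $f$.

**Splicing.** *If $g$ is a $J$-region, then $y_{(f\cap g)\cup(h\setminus g)}$ is determined by $y_f$, $y_h$ and $i_J$.*

For $g=e_t$, this point is $a_{i_t}(y_f)+b_{i_t}(y_h)$. In general, write $g=(g_0\cap e_t)\cup(g_1\setminus e_t)$ with $(J\setminus\{t\})$-regions $g_0,g_1$, and use induction on $|J|$.

In particular, a cube is determined by its indices together with $y_\varnothing$ and $y_\Lambda$.

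**Lemma 9.** *There are at least $n^Tm^{4-o(1)}$ cubes.*

*Proof.* By convexity and (2),

$$\sum_{\mathbf i\in[n]^T}\Big|\bigcap_tD_{i_t}\Big|\ge\frac{(nm^2)^T}{|D|^{T-1}}\ge n^Tm^{2-o(1)}.$$

Each term is at most $m^2$. Together with (3), this gives a $K=m^{o(1)}$ for which at least $n^Tm^{-o(1)}$ tuples are pairwise $K$-good and have intersection of size at least $m^2/K$.

Fix such a tuple and apply Lemma 7. Put $V_\alpha=\pi_\alpha(x)$, with $x$ uniform in $\Omega'$. For each $\alpha$ in turn, adjoin a conditionally independent copy $V'_\alpha$ of $V_\alpha$, given all the other variables then present.

By induction, every selection of one of $V_\alpha,V'_\alpha$ for each $\alpha$ has the same law as $(\pi_\alpha(x))_\alpha$. Each step increases the total correlation by the mutual information between $V_\alpha$ and the other variables present before that step. So each step at most doubles the total correlation, which therefore remains $o(1)$. The final joint entropy is thus at least $2\sum_\alpha H(V_\alpha)-o(1)\ge2-o(1)$, and there are at least $m^{4-o(1)}$ possible outcomes.

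For each outcome, let $y_f\in\Omega'$ be the point with coordinates $V'_\alpha$ for $\alpha\in f$ and $V_\alpha$ for $\alpha\notin f$. By Lemma 7 these points form a cube. Different outcomes give different cubes. ∎

From now on, choose a cube uniformly at random. Its law is invariant under permutations of the $T$ coordinates. It is also invariant under the relabelling $y_f\mapsto y_{f\triangle h}$ for a fixed region $h$, so all the $y_f$ have the same law.

By Lemma 9,

$$H(i_{[T]},y_\varnothing,y_\Lambda)\ge T\log n+2-o(1).$$

Each index has entropy at most $\log n$, and by (2) each point has entropy at most $1+o(1)$. Hence

$$H(y_f)=1+o(1),\qquad H(y_\varnothing,y_\Lambda)=2+o(1),\qquad H(i_{[T]}\mid y_\varnothing,y_\Lambda)=T\log n-o(1). \tag{7}$$

Put $F_J=(y_\varnothing,y_\Lambda,i_J)$. By splicing, $F_J$ determines $y_f$ for every $J$-region $f$. By (7),

$$H(i_{J'}\mid F_J)=|J'|\log n-o(1)\qquad\text{whenever }J\cap J'=\varnothing. \tag{8}$$

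We will use (8) together with the following consequence of data processing.

$(*)$ *Suppose that $I(Z;F)=o(1)$, that $V$ is a function of $F$, and that $X$ is a function of $(V,Z)$. Then $H(X\mid F)=H(X\mid V)-o(1)$.*

For a $J$-region $f$ and a coordinate $t\notin J$, define the *weight*

$$w(f)=H(\delta_{f\cap e_t}\mid y_\varnothing,y_f).$$

By symmetry, the weight does not depend on the choice of $t$, and it is invariant under permutations of the coordinates.

**Lemma 10.** *Let $J\ne[T]$. Let $f$ be a $J$-region, and let $f_1,\dots,f_k$ be disjoint $J$-regions.*

1. *$H(y_\varnothing,y_f)\le\frac32+w(f)+o(1)$.*
2. *If $g$ is a half-cube in a coordinate outside $J$, then $H(\delta_{f\cap g}\mid F_J)=w(f)+o(1)$.*
3. *$w(\bigcup_jf_j)\le\sum_jw(f_j)+o(1)$.*
4. *Let $g_1,\dots,g_k$ be half-cubes in distinct coordinates outside $J$, and put $h=\bigcup_j(f_j\cap g_j)$. Then $H(y_h\mid F_J)=\sum_jw(f_j)+o(1)$.*

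*Proof.* Part (1) is Lemma 5 applied to $i_t,y_\varnothing,y_f$. Its hypothesis holds by (8).

For $g=e_t$, part (2) follows from $(*)$. The complementary half-cube gives the same entropy, since $F_J$ determines $\delta_f$.

Part (3) follows from part (2) and additivity.

For part (4), condition on $F_J$. By splicing and additivity, $y_h$ is then equivalent to the tuple $(\delta_{f_j\cap g_j})_j$. The entries of this tuple are functions of distinct indices. By (8), those indices have conditional total correlation $o(1)$. Now apply part (2). ∎

For $r\le36M$, let $U_r$ be the sum of the weights of the $2^r$ cells of a set of $r$ coordinates. Then

$$U_0\ge\tfrac12-o(1),\qquad 0\le U_r\le1+o(1). \tag{9}$$

The first bound is Lemma 10(1) with $f=\Lambda$, combined with (7). For the upper bound on $U_r$, apply Lemma 10(4) to all $2^r$ cells and use $H(y_h)\le1+o(1)$. There are enough coordinates for this, because $T\ge r+2^r$.

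## 7. Three hybrids almost determine their majority

If $f_1,f_2,f_3$ partition $\Lambda$, then $y_{f_2}$ is the coordinatewise majority of $y_\varnothing$, $y_{f_1\cup f_2}$ and $y_{f_2\cup f_3}$. The point of the next lemma is that it does not condition on any indices.

**Lemma 11.** *Let $|J|=36$, and let $f_1,f_2,f_3$ be $J$-regions that partition $\Lambda$. Put $Y=(y_\varnothing,y_{f_1\cup f_2},y_{f_2\cup f_3})$. Then*

$$H(y_{f_2}\mid Y)\le\theta+o(1).$$

*Proof. Step 1: choosing a scale.* By (9) and pigeonhole, some $r\in\{0,36,\dots,36(M-1)\}$ satisfies

$$U_{r+36}-U_r\le\eta/8+o(1).$$

Choose a set $J'$ of $r$ coordinates disjoint from $J$, and a coordinate $t\notin J\cup J'$. Put $F=F_{J\cup J'}$. For each $J'$-cell $\kappa$, put

$$X_j^\kappa=\delta_{f_j\cap\kappa\cap e_t}\qquad(j=1,2,3).$$

By Lemma 10(2) and (3), $\sum_{\kappa,j}H(X^\kappa_j\mid F)\le U_{r+36}+o(1)$. For each $\kappa$, the three variables $X_j^\kappa$ sum to $\delta_{\kappa\cap e_t}$. So their joint entropy given $F$ is at least $w(\kappa)-o(1)$. Hence

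$$\sum_\kappa\Big(\sum_jH(X_j^\kappa\mid F)-H(X_1^\kappa,X_2^\kappa,X_3^\kappa\mid F)\Big)\le\eta/8+o(1). \tag{10}$$

*Step 2: a second cube.* Take a conditionally independent copy of the whole cube given $(Y,i_{J'},i_t)$. Mark its variables with a star, and put $\mathcal F=(F,F^*)$.

The variable $V=(Y,i_{J'})$ is a function of $F$ and also a function of $F^*$. Since $F$ and $F^*$ are independent given $(V,i_t)$,

$$I(i_t;\mathcal F)\le I(i_t;V)+2I(i_t;F\mid V)\le2I(i_t;F)=o(1). \tag{11}$$

The $X_j^\kappa$ are functions of $(F,i_t)$. So by $(*)$, inequality (10) remains true with $\mathcal F$ in place of $F$.

*Step 3: comparing the two cubes.* Fix $\kappa$, and omit it from the notation for the $X_j$. By splicing, $(Y,i_{J'},i_t)$ determines both $X_1+X_2$ and $X_2+X_3$. These sums are therefore the same in the two cubes, and we may define

$$\Delta^\kappa=X_2-X_2^*=X_1^*-X_1=X_3^*-X_3 .$$

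We claim that, given $\mathcal F$, any two of $X_1,X_2,X_3$ determine $\Delta^\kappa$.

- The pair $X_1,X_2$ gives $X_1^*+X_2^*$, and hence the point $y^*_{(f_1\cup f_2)\cap\kappa\cap e_t}$. Splicing this point with $y^*_\varnothing$ along the $J$-region $f_2$ gives $X_2^*$.
- The pair $X_2,X_3$ gives $X_2^*$ in the same way.
- The pair $X_1,X_3$ gives $X_1^*-X_3^*$. Adding $y^*_{f_3\cap\kappa}$, which $F^*$ determines, gives the point $y^*_h$ for $h=(f_1\cap\kappa\cap e_t)\cup((f_3\cap\kappa)\setminus e_t)$. Splicing along $f_1$ then gives $X_1^*$.

Now apply Han's inequality $2H(X_1,X_2,X_3)\le\sum_{j<l}H(X_j,X_l)$, conditionally on $(\mathcal F,\Delta^\kappa)$. By the claim, the extra conditioning on $\Delta^\kappa$ lowers each of these joint entropies by exactly $H(\Delta^\kappa\mid\mathcal F)$. So

$$\begin{aligned}H(\Delta^\kappa\mid\mathcal F)&\le\sum_{j<l}H(X_j,X_l\mid\mathcal F)-2H(X_1,X_2,X_3\mid\mathcal F)\\&\le2\Big(\sum_jH(X_j\mid\mathcal F)-H(X_1,X_2,X_3\mid\mathcal F)\Big).\end{aligned}$$

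Put $\Delta=\sum_\kappa\Delta^\kappa$. Summing over $\kappa$ and using (10) gives $H(\Delta\mid\mathcal F)\le\eta/4+o(1)$.

*Step 4: applying rigidity.* Put $p=y_{f_2}$ and $p^*=y^*_{f_2}$. Both are functions of $\mathcal F$. The two cubes share $y_\varnothing$ and $i_t$, so

$$\Delta=\delta_{f_2\cap e_t}-\delta^*_{f_2\cap e_t}=a_{i_t}(p)-a_{i_t}(p^*).$$

By (8) and (11),

$$H(i_t\mid p,p^*,\Delta)\ge H(i_t\mid\mathcal F)-H(\Delta\mid\mathcal F)\ge\log n-\eta/4-o(1).$$

Also $H(p^*)=1+o(1)$. So Lemma 8 applies for large $m$, and it gives

$$\theta\ge H(p^*\mid p)\ge H(p^*\mid p,Y,i_{J'},i_t)=H(p\mid Y,i_{J'},i_t)=H(p\mid Y)-o(1).$$

The first equality is the definition of the copy. The second follows from (8), because $(p,Y)$ is a function of $F_J$. ∎

## 8. The contradiction

**Lemma 12.** *For $r\in\{0,2,4\}$, we have $U_r\le\frac34U_{r+2}+\theta+o(1)$.*

*Proof.* Let $J_0$ be a set of $r$ coordinates. Assign two further coordinates to each $J_0$-cell $\kappa$, with all the assigned coordinates distinct. In total this uses at most $4+2\cdot2^4=36$ coordinates.

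The two coordinates assigned to $\kappa$ cut it into four quarters. By permutation invariance, the weights of all the quarters of all the cells sum to $U_{r+2}$. Choose half-cubes $g_\kappa$ and $g'_\kappa$ in these two coordinates so that $(\kappa\cap g_\kappa)\setminus g'_\kappa$ is a quarter of $\kappa$ of largest weight. Define

$$f=\bigcup_\kappa(\kappa\cap g_\kappa),\qquad f_2=\bigcup_\kappa(\kappa\cap g_\kappa\cap g'_\kappa),$$

$$f_1=f\setminus f_2,\qquad f_3=\Lambda\setminus f,\qquad h=f_2\cup f_3 .$$

The region $h$ omits a heaviest quarter of every cell. By Lemma 10(3),

$$w(h)\le\tfrac34U_{r+2}+o(1). \tag{12}$$

We estimate $\mathcal H=H(y_\varnothing,y_\Lambda,y_f,y_{f_2})$ in two ways.

*Lower bound.* Let $J_1$ consist of $J_0$ and the coordinates of the half-cubes $g_\kappa$. Then $f$ is a $J_1$-region. By the chain rule, (7), and Lemma 10(4) and (3),

$$\begin{aligned}\mathcal H&\ge H(y_\varnothing,y_\Lambda)+H(y_f\mid F_{J_0})+H(y_{f_2}\mid F_{J_1})\\&\ge2+U_r+\sum_\kappa w(\kappa\cap g_\kappa)-o(1)\\&\ge2+U_r+w(f)-o(1).\end{aligned}$$

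*Upper bound.* Additivity gives $y_\Lambda=y_f+y_h-y_{f_2}$. By Lemma 11, submodularity, Lemma 10(1) and (7),

$$\begin{aligned}\mathcal H&\le H(y_\varnothing,y_f,y_h)+H(y_{f_2}\mid y_\varnothing,y_f,y_h)\\&\le H(y_\varnothing,y_f)+H(y_\varnothing,y_h)-H(y_\varnothing)+\theta+o(1)\\&\le2+w(f)+w(h)+\theta+o(1).\end{aligned}$$

Together the two bounds give $U_r\le w(h)+\theta+o(1)$. Now apply (12). ∎

Apply Lemma 12 three times, and use (9) and $\theta=1/40$:

$$\frac12-o(1)\le U_0\le\frac{27}{64}U_6+\Big(1+\frac34+\frac9{16}\Big)\theta+o(1)\le\frac{307}{640}+o(1).$$

Since $307/640<1/2$, this is a contradiction. So no sequence of balanced families satisfies (2). This proves Theorem 3, and with it Theorem 1 and Corollary 2. ∎
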